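# Long time stability of linear tori for three dimensional gravity water waves

Claude

*Autonomous unpublished manuscript*

**Abstract**: *We consider pure gravity water waves in deep water over a two dimensional flat torus. For almost every torus and every $r$, we prove that most sufficiently smooth waves of size $\varepsilon$ exist, and stay close to an invariant torus of the linear flow, up to time $\varepsilon^{-r}$. The proof builds a normal form, one amplitude scale at a time, in a tame class of Hamiltonians which also describes the motion of the surface particles.*

## 1 Introduction and main results

Ever since the local theory of Wu [W] (see also [L, ABZ]), the lifespan of small solutions has been a central question for the gravity water waves system
$$\eta_t=G(\eta)\psi,\qquad \psi_t=-\eta-\frac12|\nabla\psi|^2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}.\tag{1.1}$$
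The fluid has infinite depth and lies below the graph of $\eta$. The function $\psi$ is the trace of the velocity potential, and $G(\eta)$ is the Dirichlet–Neumann operator.

Periodic waves have no dispersive decay. For a one dimensional interface and data of size $\varepsilon$, Berti, Feola and Pusateri [BFP] reach the time $\varepsilon^{-3}$, using the integrable quartic normal form of [DZ, CW]. Random data are studied in [DIP, BGMS]. With surface tension as a parameter, Berti and Delort [BD] reach every power of $\varepsilon^{-1}$. Much less is known for a two dimensional interface. With generic surface tension, Ionescu and Pusateri [IP] obtain $\varepsilon^{-5/3+}$, recently improved to $\varepsilon^{-2}$ by Feola, Montalto and Murgante [FMM]. For (1.1) itself, Zheng [Z] obtains $\varepsilon^{-2}$. Apart from special solutions, such as the traveling waves of [IoP], we know of no longer lifespan.

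One may therefore ask whether three dimensional periodic waves live up to time $\varepsilon^{-r}$ with $r$ arbitrary. For semilinear equations, such times come from Birkhoff normal forms [BG]. Cong, Gao and Liu [CGL] obtained them near the KAM tori of the nonlinear wave equation. Their idea is to choose a tame property which survives successive normal form iterations, to normalize the low modes, and to let tameness control the others. We apply this idea to (1.1). There are three obstacles.

(1) Every torus carries exact resonances, so the small divisors must come from the data, as in [B, BFG1] and, on generic tori, [BC]. They are then as small as the actions. We use a tame class which depends on an amplitude scale and reproduces itself when that scale is lowered.

(2) The twist condition involves complicated interaction coefficients. We avoid computing them by collapsing the lattice onto a line. There a long wave acts on a shorter one only through a Doppler shift, as observed in [LP].

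(3) The system is quasilinear, and transport dominates dispersion. We add a surface particle to the Hamiltonian, so that the normal form also bounds the stretching of the surface. This replaces the straightening of the transport term in [BBHM, FG]. High norms then grow at most polynomially, which suffices for very smooth data, as in [BFG2, BBGI].

Let $\mathbb T$ be a two dimensional flat torus, with lattice of wave vectors $\Lambda=\mathbb Z\xi_1+\mathbb Z\xi_2$. Put $Q=(|\xi_1|^2,\xi_1\cdot\xi_2,|\xi_2|^2)$. We call $\mathbb T$ *Diophantine* if for each $d$ there is $C$ such that
$$|q(Q)|\ge C^{-1}\|q\|^{-C}\tag{1.2}$$
for every nonzero integer polynomial $q$ of degree at most $d$. Here $\|q\|$ is the largest modulus of a coefficient. By the Remez inequality, $\{|q|\le t\}$ has measure $O(t^{1/d})$ in any bounded set. Hence almost every torus is Diophantine, by the Borel–Cantelli lemma.

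We take $\eta,\psi$ with zero mean, which (1.1) preserves, and identify $u=(\eta,\psi)$ with
$$z=\frac{|D|^{-1/4}\eta+i|D|^{1/4}\psi}{\sqrt2}=|\mathbb T|^{-1/2}\sum_{\xi\in\Lambda\setminus0}z_\xi e^{i\xi\cdot x}.$$

**Theorem 1.1.** *Let $\mathbb T$ be Diophantine and let $r,m\ge1$ be integers. There is $s>0$ with the following property. Let $c:(0,\infty)\to(0,1]$ be nonincreasing, with*
$$c(t)\le C_0t^{-s},\qquad c(t)\le C_0(1+t)^2c(2t)\tag{1.3}$$
*for some $C_0$. Take the initial datum*
$$z_\xi(0)=\varepsilon\,c(|\xi|)\,g_\xi,$$
*where the $g_\xi$ are independent standard complex Gaussians. If $\varepsilon$ is small enough, then with probability at least $1-\varepsilon^{1/7}$ the solution of (1.1) exists for $|t|\le\varepsilon^{-r}$ and satisfies*
$$\Big(\sum_\xi|\xi|^{2m}\big(|z_\xi(t)|-|z_\xi(0)|\big)^2\Big)^{1/2}\le\varepsilon^{5/4}\qquad\text{for all }|t|\le\varepsilon^{-r}.\tag{1.4}$$

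**Remark 1.** The left side of (1.4) is the $H^m$ distance from $z(t)$ to the linear torus $\{|z_\xi|=|z_\xi(0)|\}$. One may take $c(t)=(1+t)^{-s}$. The choice $c(t)=e^{-\ln^2(1+t)}$ works for all $r$ and $m$ at once. We claim nothing for rectangular tori, for the exceptional data, or for the highest Sobolev norm of the datum.

In §2 we define the tame class. In §3 we construct the normal form for a finite dimensional system, estimate the resonant set, and prove long time stability. In §4 we prove Theorem 1.1. The auxiliary lemmas are proved in §5.

## 2 Definition of the tame class

Write $\omega_\xi=|\xi|^{1/2}$, $I_\xi=|z_\xi|^2$ and $\|u\|_\sigma=\|\eta\|_{H^\sigma}+\|\psi\|_{H^\sigma}$. Let $E_N$ be the space of $z$ supported in $0<|\xi|\le N$, and $\Pi_N$ the projection onto it.

The parameters are chosen in this order: a large integer $R\ge10(r+2)$ depending on $r$ and $m$, a small $\delta$, a large $s$, and a small $\varepsilon$. We set
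$$N=\varepsilon^{-\delta},\qquad N_0=\varepsilon^{-R/s}.$$

The notations $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le C'N^CY$, where **the exponent $C$ is independent of $\delta$, $s$ and $\varepsilon$**, and $C'$ is independent of $\varepsilon$. Only finitely many such bounds are used. We may therefore take $\delta$ so small that each factor $C'N^C$ is below $\varepsilon^{-1/100}$. Since $s$ is chosen after $\delta$, any given power of $N_0$ is $o(N)$. On $E_{CN}$, all Sobolev norms of order independent of $\delta$ are equivalent in the sense of $\lesssim$, and $|\cdot|$ denotes any of them.

For $0<|\xi|\le N$ put
$$a_\xi=\max\{\varepsilon c(|\xi|),\varepsilon^R\},\qquad b_\xi=Na_\xi,\qquad \mathcal D_\theta=\{z\in E_N:|z_\xi|\le\theta b_\xi\text{ for all }\xi\}.$$
Let $\mathbb G$ be the law of $(a_\xi g_\xi)$ on $E_N$. By (1.3), for each fixed $K$,
$$a_\xi=\varepsilon^R\ \text{ if }|\xi|>N_0,\qquad b_{\xi'}\lesssim b_\xi\ \text{ if }|\xi'|\ge|\xi|/K.\tag{2.1}$$

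The phase space is $E_N\times\mathbb T\times\mathbb R^2\ni(z,x,p)$, with bracket
$$\{F,F'\}=-i\sum_\xi\big(F_{z_\xi}F'_{\bar z_\xi}-F_{\bar z_\xi}F'_{z_\xi}\big)+F_x\cdot F'_p-F_p\cdot F'_x .$$
For a finitely supported integer vector $\nu=(\nu_\xi)$ let $|\nu|=\sum|\nu_\xi|$ and
$$\omega(\nu)=\sum\nu_\xi\omega_\xi,\qquad\kappa(\nu)=\sum\nu_\xi\xi,\qquad e_\nu=e^{i\kappa(\nu)\cdot x}\prod z_\xi^{\nu_\xi^+}\bar z_\xi^{\,\nu_\xi^-}.$$
For a function $f(I,p)$ we have
$$\{e_\nu,f\}=-i(D_\nu f)e_\nu,\qquad D_\nu=\nu\cdot\partial_I-\kappa(\nu)\cdot\partial_p.\tag{2.2}$$
The triangle inequality and the strict subadditivity of the square root give
$$\kappa(\nu)=0,\quad0<|\nu|\le3\quad\Longrightarrow\quad\omega(\nu)\ne0.\tag{2.3}$$

**Definition 2.1.** Let $0<\mu\le\lambda\le1$ and $\beta_\xi=\max\{\lambda,b_\xi\}$. Consider
$$F=\sum_{|\nu|\le K}F_\nu(I,p)e_\nu,$$
where the $F_\nu$ are smooth and $K$ is independent of $\delta,s,\varepsilon$. We write $F\in\mathcal T(S;\lambda,\mu)$ if, for each $\alpha$,
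$$|\partial_{I,p}^\alpha F_\nu(I,0)|\lesssim S\mu^{-2|\alpha|}\prod_\xi\beta_\xi^{-|\nu_\xi|}\qquad\text{for }0\le I_\xi\le b_\xi^2.\tag{2.4}$$

**Definition 2.2.** $F$ is *admissible* if it is real and $F_\nu(I,0)=0$ whenever $\kappa(\nu)\neq0$. It is *resonant* if $F_\nu=0$ whenever $\omega(\nu)\ne0$.

**Remark 2.** The class $\mathcal T$ grows when $\lambda$ or $\mu$ decreases. A real $F$ is admissible exactly when $F|_{p=0}$ is independent of $x$. Its flow then preserves $\{p=0\}$. On that set $z$ follows the Hamiltonian flow of $F|_{p=0}$, which preserves volume in $E_N$. Brackets preserve both properties in Definition 2.2.

## 3 The abstract results

Consider $\mathcal H=\mathcal N+P$, where
$$\mathcal N=\sum\omega_\xi I_\xi+\frac12\sum A_{\xi\xi'}I_\xi I_{\xi'}+\sum(p\cdot v_\xi)I_\xi,\tag{3.1}$$
$A$ is symmetric, and $A_{\xi\xi'},v_\xi$ are real and $O(1)$. We assume that $P$ is admissible and resonant. We also assume that it is a combination, with coefficients $O(1)$, of monomials in $I,p$ times $e_\nu$, of degree between $5$ and $R+2$. Here $z$ has degree one and $p$ has degree two. The last assumption is the following.

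*Twist condition.* For each fixed $K$, if $0<|\nu|\le K$ and $\xi_*$ is a shortest vector in the support of $\nu$, then
$$\Big|\sum_\xi\nu_\xi\big(A_{\xi\xi_*}-\xi\cdot v_{\xi_*}\big)\Big|\gtrsim1.\tag{3.2}$$

Set
$$\lambda_j=\varepsilon^{1+j/12},\qquad\gamma_j=\lambda_{j+2}^2,\qquad J=12r.$$
In this section $C(r)$ denotes constants depending only on $r$, and all estimates are taken at $p=0$.

**Theorem 3.1** (Normal form). *Fix an integer $l_0\geq 2$, independent of $\delta$. There are Hamiltonians $\mathcal H_j=\mathcal N_j(I,p)+P_j$ for $0\le j\le J$, with $\mathcal H_0=\mathcal H$, and admissible $\chi_j$ for $j<J$, such that the following hold.*

*(1) $P_j$ is admissible and resonant, has no term with $\nu=0$, and*
$$P_j\in\mathcal T(\varepsilon\lambda_j^4;\lambda_j,\lambda_{j+1}),\qquad|\partial^\alpha(\mathcal N_j-\mathcal N)|\lesssim\varepsilon^{2/3}\lambda_{j+1}^{4-2|\alpha|}\quad(|\alpha|\ge2).\tag{3.3}$$

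*(2) For $z\in\mathcal D_{9/10}$ and $|\tau|\le1$, the flow $\Psi_j^\tau$ of $\chi_j$ changes $z_\xi$ by $O(\varepsilon^{1/3}b_\xi)$ and $I$ by $O(\varepsilon^{1/3}\gamma_j)$. Its first and second derivatives are bounded by $\varepsilon^{-2r-4}$ and $\varepsilon^{-C(r)}$ respectively.*

*(3) Let $d^j_\nu=D_\nu\mathcal N_j$. Let $\mathcal V_j$ be the set of $\nu$ occurring in $P_j$ whose support contains some $\xi$ with $b_\xi>\lambda_{j+1}$. Near any point as in (2) whose orbit satisfies $|d_\nu^j|>\gamma_j$ for all $\nu\in\mathcal V_j$ and $0\le\tau\le1$, we have*
$$\mathcal H_j\circ\Psi_j^1=\mathcal H_{j+1}+\mathcal E_j .$$
*The derivatives of $\mathcal E_j$ up to order two are bounded by $\varepsilon^{l_0/3-C(r)}$.*

*Proof.* Monomials of degree at least five belong to $\mathcal T(\varepsilon^5;\varepsilon,\varepsilon)$. Moving the $\nu=0$ part of $P$ into $\mathcal N_0$ gives (1) for $j=0$.

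Assume (1) for $j$. Write $P_j=P^a+P^b$, where $P^a$ collects the terms with $\nu\in\mathcal V_j$. We cut off the resonant zones smoothly, as in [DH]. Fix a smooth odd function $\operatorname{inv}$ with $\operatorname{inv}(t)=1/t$ for $|t|\ge1$, and put
$$\chi_j=\sum_{\nu\in\mathcal V_j}i\gamma_j^{-1}\operatorname{inv}(d_\nu^j/\gamma_j)\,P_{j,\nu}\,e_\nu .$$
This function is admissible and resonant. By (3.3), $|\partial^\alpha d^j_\nu|\lesssim\gamma_j^{1-|\alpha|}$ for $|\alpha|\ge1$. Since $\varepsilon\lambda_j^4=\varepsilon^{1/3}\gamma_j^2$, we get
$$\chi_j\in\mathcal T(\varepsilon^{1/3}\gamma_j;\lambda_j,\lambda_{j+2}).\tag{3.4}$$
As $\gamma_j\ge\varepsilon^{2r+3}$, Lemma 5.1(2),(3) gives the bounds in (2) up to first derivatives. Each derivative of $\chi_j$ in $(z,x,p)$ costs $O(\gamma_j^{-1})$, so Duhamel's formula bounds the second derivatives of the flow.

Let $\operatorname{ad}F=\{F,\chi_j\}$. Where all $|d_\nu^j|>\gamma_j$, (2.2) gives $\operatorname{ad}\mathcal N_j=-P^a$. Taylor's formula then gives the identity in (3), with
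$$\mathcal H_{j+1}=\mathcal N_j+P^b+\sum_{1\le l<l_0}\Big(\frac{\operatorname{ad}^lP_j}{l!}-\frac{\operatorname{ad}^lP^a}{(l+1)!}\Big),\tag{3.5}$$
$$\mathcal E_j=\int_0^1\Big(\frac{(1-\tau)^{l_0-1}}{(l_0-1)!}\operatorname{ad}^{l_0}P_j-\frac{(1-\tau)^{l_0}}{l_0!}\operatorname{ad}^{l_0}P^a\Big)\circ\Psi_j^\tau\,d\tau .$$
We use (3.5) to define $\mathcal H_{j+1}$ everywhere. By (3.4) and Lemma 5.1(1), each application of $\operatorname{ad}$ gains a factor $\varepsilon^{1/3}$ in $\mathcal T(\,\cdot\,;\lambda_j,\lambda_{j+2})$. With (2), this bounds $\mathcal E_j$. It remains to check (1) for $j+1$.

**Case 1: the sum in (3.5).** Since $\varepsilon^{4/3}\lambda_j^4=\varepsilon\lambda_{j+1}^4$, this sum belongs to $\mathcal T(\varepsilon\lambda_{j+1}^4;\lambda_{j+1},\lambda_{j+2})$. We add its $\nu=0$ part to $\mathcal N_j$. The second bound in (3.3) persists because $\varepsilon\lambda_{j+1}^4=\varepsilon^{2/3}\lambda_{j+2}^4$.

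**Case 2: the terms of $P^b$.** Here $b_\xi\le\lambda_{j+1}$ on the support of $\nu$. The known bound on $\partial^\alpha P_{j,\nu}$ is therefore
$$\varepsilon^{1-|\alpha|/6}\lambda_j^{4-|\nu|-2|\alpha|},$$
and the required bound is the same expression with $\lambda_{j+1}$ in place of $\lambda_j$. The first implies the second when $|\nu|+2|\alpha|\ge4$. Since $\nu\ne0$ and $\omega(\nu)=0$, we have $|\nu|\ge2$. The only remaining case is $\alpha=0$, $|\nu|\le3$. Then $\kappa(\nu)\ne0$ by (2.3), so $P_{j,\nu}(I,0)=0$ by admissibility. ∎

We now fix $l_0$, depending on $r$ and $R$, so that each $\mathcal E_j\circ\Psi^1_{j+1}\circ\dots\circ\Psi^1_{J-1}$ has derivatives up to order two bounded by $\varepsilon^{2R}$. For $\zeta\in\mathcal D_{1/2}$ put $\zeta^0=\zeta$ and $\zeta^{j+1}=\Psi_j^{-1}(\zeta^j)$, using the induced maps of $E_N$. Define the resonant set
$$\mathcal R=\big\{\zeta\in\mathcal D_{1/2}:\ |d_\nu^j(I(\zeta^j),0)|<2\gamma_j\text{ for some }j<J,\ \nu\in\mathcal V_j\big\}.$$

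**Theorem 3.2** (Measure estimate). $\mathbb G(\mathcal R)\lesssim\varepsilon^{1/6}$.

*Proof.* Fix $j$ and $\nu\in\mathcal V_j$, and let $\xi_*$ be a shortest vector in the support of $\nu$. Since $c$ is nonincreasing, $a_{\xi_*}>\lambda_{j+1}/N$. By (3.2) and (3.3), $|\partial_{I_{\xi_*}}d_\nu^j|\gtrsim1$ on $\mathcal D_1$. Under $\mathbb G$ the actions are independent, and $I_{\xi_*}$ has density at most $a_{\xi_*}^{-2}$. By Fubini's theorem,
$$\mathbb G\big(\mathcal D_1\cap\{|d_\nu^j|<2\gamma_j\}\big)\lesssim\gamma_j/\lambda_{j+1}^2=\varepsilon^{1/6}.$$
Apply Lemma 5.2 to $\zeta\mapsto\zeta^j$, and sum over the $O(1)$ pairs $(j,\nu)$. ∎

**Theorem 3.3** (Long time stability). *Consider an orbit of $\mathcal H$ with $p=0$, any $x(0)$, and $\zeta(0)\in\mathcal D_{1/2}\setminus\mathcal R$. For $|t|,|t'|\le\varepsilon^{-r}$,*
$$\big||\zeta_\xi(t)|-|\zeta_\xi(0)|\big|\lesssim\varepsilon^{1/3}b_\xi,\tag{3.6}$$
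*and the linearized flow from time $t'$ to time $t$ has norm at most $\varepsilon^{-C_1}$, where $C_1=(2J+1)(2r+4)$.*

It is essential below that $C_1$ does not depend on $R$.

*Proof.* Let $\Psi=\Psi^1_0\circ\dots\circ\Psi^1_{J-1}$ and follow the corresponding orbit $\zeta^J(t)$ of $\mathcal H\circ\Psi$. Consider the times up to which $\zeta^J\in\mathcal D_{2/3}$ and its actions have moved by at most $\varepsilon^{1/2}\gamma_{J-1}$.

The $\gamma_j$ decrease. By Theorem 3.1(2), the actions along the orbit of $\chi_j$ from $\zeta^{j+1}(t)$ to $\zeta^j(t)$ are thus within $O(\varepsilon^{1/3}\gamma_j)$ of $I(\zeta^j(0))$. Since $d^j_\nu$ has Lipschitz constant $O(1)$ in $I$, we have $|d_\nu^j|>\gamma_j$ there. Hence near the orbit $\mathcal H\circ\Psi=\mathcal N_J+P_J$, up to a remainder whose derivatives up to order two are $O(\varepsilon^{2R})$.

We have $\lambda_J=\varepsilon^{r+1}$ and $b_\xi\ge\varepsilon^R$. Lemma 5.1(2) gives
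$$\Big|\frac d{dt}|\zeta^J_\xi|\Big|\lesssim\lambda_J^2b_\xi,\qquad|\dot I|\lesssim\varepsilon\lambda_J^4 .$$
Over the time $\varepsilon^{-r}$, these quantities change by $O(\varepsilon b_\xi)$ and $O(\varepsilon\gamma_{J-1})$. By continuity, both conditions above hold on the whole interval, and (3.6) follows.

By Lemma 5.1(3), the linearized flow of $\mathcal H\circ\Psi$ has growth rate $O(\lambda_J^2)$ in the norm (5.1). The remainder adds only $O(\varepsilon^{2R}\lambda_{J+1}^{-2})$ to this rate. The Euclidean norm of this flow is therefore at most $\varepsilon^{-2r-4}$. Conjugation by $\Psi$ contributes $2J$ further factors of this size. ∎

## 4 Proof of Theorem 1.1

Write (1.1) as $u_t=X(u)$. It is Hamiltonian, with $H=\frac12\int(\psi G(\eta)\psi+\eta^2)$, and reads $\dot z_\xi=-i\partial_{\bar z_\xi}H$. The vertical and horizontal velocities at the surface are
$$B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .$$
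We quote five known facts. The proofs of the first four do not depend on the period lattice.

**(W1)** [CN, BMV] For each integer $\sigma\ge2$, the maps $X,V,B$ are analytic and bounded from a small ball of $H^{\sigma+2}$ to $H^\sigma$. They commute with translations.

**(W2)** [L] Let $\mathcal B(h,\varphi)=(h,\varphi+Bh)$. Then $X'(u)=\mathcal BM\mathcal B^{-1}$, where
$$M(h,\varphi)=\big(G(\eta)\varphi-\nabla\cdot(Vh),\ -V\cdot\nabla\varphi-(1+V\cdot\nabla B)h\big).$$
Thus, along any path $u(t)$, the equation $w_t=X'(u)w+f$ becomes $y_t=\mathcal L_uy+\mathcal B^{-1}f$ for Alinhac's good unknown $y=\mathcal B^{-1}w$. Here
$$\mathcal L_u(h,\varphi)=\big(G(\eta)\varphi-\nabla\cdot(Vh),\ -V\cdot\nabla\varphi-\mathfrak ah\big),\qquad\mathfrak a=1+B_t+V\cdot\nabla B.$$

**(W3)** [T, AM] $G(\eta)$ is a symmetric classical pseudodifferential operator with principal symbol
$$\mathfrak g=\big((1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}.$$
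If $\eta(t,x)$ ranges over a bounded set of $C^\infty$, then $G(\eta)-\mathrm{Op}(\mathfrak g)$ and each of its time derivatives range over bounded sets of $OPS^0$.

**(W4)** [W, ABZ, P] There is $m_0$ such that smooth data which are small in $H^{m_0}$ give a smooth solution, which continues as long as it stays small in $H^{m_0}$. Solutions are unique in $C_tH^{m_0}$.

**(W5)** [DZ, CW]; see [BFP, §1]. On $\mathbb R/2\pi\mathbb Z$, the quartic part of the formal Birkhoff normal form of $H$ is
$$\frac1{2\pi}\sum_{k,l}\Big(kl\min\{|k|,|l|\}-\frac12|k|^3\delta_{kl}\Big)I_kI_l .$$

We may increase $m$, and it suffices to prove (1.4) with $m-1$ in place of $m$. We treat $t\ge0$, the other direction being the same.

**Step 1. Normalize the wave together with a surface particle.**

Consider real formal series $f(z)+p\cdot v(z,x)$ in all the modes. They are made of monomials in $I$ times $e_\nu$, with $\kappa(\nu)=0$ in $f$. In each degree, we require the coefficients to be bounded by a power of the largest wave vector. We discard terms quadratic in $p$ from brackets.

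These series form a Lie algebra. Indeed, a contracted wave vector always belongs to a monomial with $\kappa(\nu)=0$, and is determined by the other wave vectors of that monomial. On $p=0$, such a series has the vector field $\dot z=X_f(z)$, $\dot x=v(z,x)$, which the discarded terms do not affect.

By (W1), $H(z)+p\cdot V[z](x)$ belongs to this algebra. By Lemma 5.3, a nonzero $\omega(\nu)$ is bounded below by a negative power of the largest wave vector. Birkhoff's algorithm therefore removes all monomials with $\omega(\nu)\ne0$ up to degree $R+2$.

Let $Z(\zeta)+p\cdot v(\zeta,x)$ be the result, truncated at that degree. Let $(\Phi(\zeta),\Xi(\zeta,x))$ be the transformation induced on $p=0$, truncated at degree $R$. Then $\Phi(\zeta)=\zeta+O(|\zeta|^2)$ and $\Xi=x+O(|\zeta|)$. For $\zeta\in E_N$ with $|\zeta|\lesssim\varepsilon$, (W1) and Taylor's formula give
$$X(\Phi(\zeta))=d\Phi(\zeta)X_Z(\zeta)+O(|\zeta|^{R+1})\quad\text{in }H^2,\tag{4.1}$$
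$$V[\Phi(\zeta)]\circ\Xi=(\partial_x\Xi)\,v+(d_\zeta\Xi)\,X_Z(\zeta)+O(|\zeta|^{R+1})\quad\text{in }C^m.\tag{4.2}$$
The derivative in $\zeta$ of the remainder in (4.1) is $O(|\zeta|^R)$.

**Step 2. Identify the terms of degree at most four.**

By (2.3), $Z$ has no cubic terms, and $v$ has no linear terms. By Lemma 5.3, a resonance holds separately on each line through the origin. A line meeting the support of a resonant $\nu$ therefore carries at least two units of $|\nu|$. If it carries exactly two, they form a factor $z_\xi\bar z_{-\xi}$.

Two such factors on different lines have $\kappa(\nu)\ne0$. So every quartic monomial of $Z$ is either a product of actions or supported on a line. Likewise, the quadratic monomials of $v$ involve only one pair $\pm\xi$.

The quartic part $Z_4$ is the resonant part of $H_4+\frac12\{H_3,\chi\}$, where $\chi$ removes $H_3$. The terms $H_3$ and $H_4$ come from the expansion
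$$G(\eta)=|D|-\nabla\cdot\eta\nabla-|D|\eta|D|-\tfrac12\big(|D|^2\eta^2|D|+|D|\eta^2|D|^2\big)+|D|\eta|D|\eta|D|+\cdots .$$
Thus the kernel of $|\mathbb T|Z_4$ is rotation invariant and homogeneous of degree three. For collinear vectors it is the kernel of the one dimensional problem. By (W5), $Z_4=\frac12\sum A_{\xi\xi'}I_\xi I_{\xi'}$, and
$$|\mathbb T|A_{\xi\xi'}=2\,\xi\cdot\xi'\min\{|\xi|,|\xi'|\}-|\xi|^3\delta_{\xi\xi'}\qquad\text{if }\xi\parallel\xi'.\tag{4.3}$$

The same expansion shows that $|\mathbb T|A_{\xi\xi'}=\mathcal A(\xi,\xi')$ for $\xi\ne\pm\xi'$, where $\mathcal A$ is a fixed rational function, over $\mathbb Q$, of $\omega_\xi,\omega_{\xi'},\omega_{\xi+\xi'},\omega_{\xi-\xi'}$. Its denominator is a product of these four numbers and of three-wave divisors, which do not vanish. So $\mathcal A$ is continuous on the set of real vectors with $\xi,\xi',\xi\pm\xi'\ne0$. By (4.3) and continuity,
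$$\mathcal A(\xi,\xi')=2|\xi'|\,\xi\cdot\xi'\qquad\text{for all collinear }\xi,\xi'\in\mathbb R^2\text{ with }|\xi|>|\xi'|>0.\tag{4.4}$$

Next we compute the quadratic part $v_2$ of $v$, which is the Stokes drift. Let $(\eta_1,\psi_1)$ be a linear wave supported on $\pm\xi$, so that $\partial_t\eta_1=|\xi|\psi_1$ and $\partial_t\psi_1=-\eta_1$. Let $(\eta_2,\psi_2)$ be the quadratic part of $\Phi$ on this wave, and let $\langle\cdot\rangle$ be the time average. Degree one of (4.2) shows that the linear part of $\Xi$ is $\nabla\eta_1/|\xi|$. Averaging degree two of (4.2) and of (4.1) gives
$$v_2=\big\langle\nabla\psi_2-|\xi|\psi_1\nabla\eta_1+|\xi|^{-1}(\nabla\eta_1\cdot\nabla)\nabla\psi_1\big\rangle,$$
$$|D|\langle\psi_2\rangle=|\xi||D|\langle\eta_1\psi_1\rangle+\nabla\cdot\mathbf m,\qquad\mathbf m=\langle\eta_1\nabla\psi_1\rangle.$$

Since $\eta_1=-\partial_t\psi_1$, we have $\langle\eta_1\psi_1\rangle=\langle\nabla\eta_1\cdot\nabla\psi_1\rangle=0$. Hence $\nabla\cdot\mathbf m=0$ and $\langle\psi_2\rangle=0$. The vector $\mathbf m$ is parallel to $\xi$ and depends only on $\xi\cdot x$. It is therefore constant, equal to its mean $|\mathbb T|^{-1}\xi(I_\xi-I_{-\xi})$. Each of the last two terms in $v_2$ equals $|\xi|\mathbf m$. We conclude that
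$$v_2=\sum v_\xi I_\xi,\qquad v_\xi=2|\mathbb T|^{-1}|\xi|\,\xi.\tag{4.5}$$
So the restriction $\mathcal H$ of $Z+p\cdot v$ to $E_N$ has the form required in §3.

**Step 3. Verify the twist condition.**

By (4.3) and (4.5), the vectors $\xi\ne\xi_*$ on the line of $\xi_*$ contribute nothing to (3.2). The sum in (3.2), multiplied by $|\mathbb T|$, is therefore
$$\Delta=-\nu_{\xi_*}|\xi_*|^3+\sum_{\xi\nparallel\xi_*}\nu_\xi\big(\mathcal A(\xi,\xi_*)-2|\xi_*|\,\xi\cdot\xi_*\big).$$
Keep the integer coordinates $n,n_*$ of these vectors fixed, and regard $\Delta$ as a function of $Q$.

Choose $\mathbf w\in\mathbb R^2$ nearly orthogonal to $n_*$, so that $0<|n_*\cdot\mathbf w|<|n\cdot\mathbf w|$ for every $n$ in the last sum. Let the basis $\xi_1,\xi_2$ tend to the collinear vectors $(\mathbf w_1,0),(\mathbf w_2,0)$. By (4.4) every term of the sum tends to zero, and
$$\Delta\to-\nu_{\xi_*}|n_*\cdot\mathbf w|^3\ne0.$$
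Hence $\Delta$ is not identically zero. Write it over a common denominator. At our torus, the numerator is $\gtrsim1$ in modulus by Lemma 5.3, and the denominator is $O(1)$. This proves (3.2).

**Step 4. Construct an approximate solution.**

Let $\Phi^N$ be the composition of the exact time-one flows of the generators of Step 1, restricted to $p=0$ and $E_N$. These generators lie in $\mathcal T(\varepsilon^3;\varepsilon,\varepsilon)$. By Lemma 5.1(2), $\Phi^N$ and its inverse move $z_\xi$ by $O(\varepsilon b_\xi)$. Put
$$\tilde z=(a_\xi g_\xi)_{|\xi|\le N},\qquad\zeta(0)=(\Phi^N)^{-1}(\tilde z).$$

With probability at least $1-\varepsilon$, we have $|g_\xi|\le\frac14\max\{N,|\xi|\}$ for all $\xi$, and then $\zeta(0)\in\mathcal D_{1/2}$. By Theorem 3.2 and Lemma 5.2, with probability at least $1-\varepsilon^{1/7}$ we have in addition $\zeta(0)\notin\mathcal R$. Fix such an outcome.

Let $\zeta(t)\in\mathcal D_1$ be the solution of $\dot\zeta=\Pi_NX_Z(\zeta)$ given by Theorem 3.3, and set
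$$\zeta^\flat=\Pi_{N_0}\zeta,\qquad U=\Phi(\zeta^\flat)\in E_{RN_0}.$$
By (2.1) and Lemma 5.1(2), $\zeta-\zeta^\flat$ and its time derivative are $O(\varepsilon^R)$. Also $X_Z(\zeta^\flat)\in E_{(R+1)N_0}\subset E_N$. Hence
$$\dot\zeta,\quad\dot\zeta^\flat,\quad X_Z(\zeta),\quad X_Z(\zeta^\flat)\quad\text{agree up to }O(\varepsilon^R).\tag{4.6}$$
The map $\Phi^N$ is analytic on a ball of radius $\gtrsim1$, and its Taylor polynomial of degree $R$ agrees with $\Phi$ on $E_{N_0}$. Together with (4.1), this gives
$$\|U_t-X(U)\|_2\lesssim\varepsilon^R,\qquad U(0)=\tilde z+O(\varepsilon^R).\tag{4.7}$$

We also need many derivatives of $U$. Since $Z$ is resonant, $(e^{i\omega_\xi t}\zeta_\xi)$ solves a polynomial system whose vector field is $O(\varepsilon^3)$ on complex balls of radius $O(\varepsilon)$. It thus extends analytically to unit discs in $t$, with bound $O(\varepsilon)$. By Cauchy's estimates,
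$$\|\partial_t^iU\|_\ell\le C_{i,\ell}\,\varepsilon N^CN_0^{\,i+\ell+1},\qquad C\text{ independent of }i,\ell,\delta,s.\tag{4.8}$$

Let $k=4m+1$ and $s\ge k+5+R/\delta$. Until the last step, $u$ denotes the smooth solution whose datum is the projection of the given datum onto $E_{N'}$, for some $N'\ge N$. All bounds will be uniform in $N'$. Put $w=u-U$. By (1.3) and (4.7),
$$\|u(0)\|_{k+1}\le1,\qquad\|w(0)\|_m\lesssim\varepsilon^R.$$
Assume that for some $T\le\varepsilon^{-r}$
$$\|w(t)\|_m\le\varepsilon^{R/2}\qquad\text{on }[0,T].\tag{4.9}$$
Then $\|u\|_m\le\varepsilon^{1/2}$, and by (W1) and (4.7),
$$w_t=X'(U)w+f,\qquad\|f\|_2\lesssim\varepsilon^R.\tag{4.10}$$

**Step 5. Estimate the error in a low norm.**

We first claim that $dX_Z(\zeta^\flat)$ maps $E_N$ into itself. Otherwise $Z$ contains a monomial with wave vectors $|\xi'|\le N<|\xi|$ and at most $R$ others, all of length at most $N_0$. From $\kappa(\nu)=0$ we get $|\xi|-|\xi'|\le RN_0$, so
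$$\omega_\xi+\omega_{\xi'}>N^{1/2},\qquad0<\omega_\xi-\omega_{\xi'}\le RN_0N^{-1/2}.$$
Since $\omega(\nu)=0$, one of these two numbers is a signed sum of the other frequencies. By Lemma 5.3, it lies between $N_0^{-C}$ and $RN_0^{1/2}$. This is impossible for large $s$, which proves the claim.

Let $\zeta'(t)\in E_N$ solve $\dot\zeta'=\Pi_NdX_Z(\zeta)\zeta'$, with $|\zeta'(t_0)|\lesssim1$ for some $t_0\in[0,T]$. Theorem 3.3 gives $|\zeta'|\lesssim\varepsilon^{-C_1}$. By the claim,
$$\dot\zeta'=dX_Z(\zeta^\flat)\zeta'+O(\varepsilon^{R-C_1}).$$
Put $W=d\Phi(\zeta^\flat)\zeta'$. Differentiating (4.1) and using (4.6), we obtain
$$W_t=X'(U)W+O(\varepsilon^{R-C_1}).$$
The operator $X'(U)$ is Hamiltonian for the form $\Omega(w,W)=\int(w_1W_2-w_2W_1)$. So (4.10) gives $\frac d{dt}\Omega(w,W)=O(\varepsilon^{R-C_1})$, and
$$|\Omega(w,W)(t_0)|\lesssim\varepsilon^{R-C_1-r}.$$

Given a unit vector $W_0\in E_{N/2}$, choose
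$$\zeta'(t_0)=\sum_{0\le j<R}\big(1-d\Phi(\zeta^\flat(t_0))\big)^jW_0 .$$
The operator $1-d\Phi(\zeta^\flat)$ is $O(\varepsilon)$ and shifts wave vectors by at most $RN_0$. Hence $\zeta'(t_0)\in E_N$ and $W(t_0)=W_0+O(\varepsilon^R)$. Since $W_0$ and $t_0$ are arbitrary,
$$\|\Pi_{N/2}w\|_0\lesssim\varepsilon^{R-C_1-r}.$$

Take $\rho=1+R/\delta$, so that $N^{1-\rho}=\varepsilon^R$. Then also $\|w\|_{1-\rho}\lesssim\varepsilon^{R-C_1-r}$. For $s$ large, (4.8) shows that Lemma 5.4 applies to the path $U$ with this $\rho$. It also shows that $B[U]$ is a bounded multiplier on $H^{1-\rho}$. Applying the lemma to $\mathcal B^{-1}w$ yields
$$\|w(t)\|_{-1/4}\lesssim\varepsilon^{R-C_1-2r}\qquad\text{on }[0,T].\tag{4.11}$$

**Step 6. Show that the high norm is polynomially bounded.**

In this step, $C_*$ denotes exponents that depend only on $r$ and $m$.

*The particle flow.* Let $x(t,x_0)$ solve $\dot x=v(\zeta(t),x)$ with $x(0)=x_0$, and put $\mathcal X(t,x_0)=\Xi(\zeta(t),x(t,x_0))$. These are diffeomorphisms of $\mathbb T$. By Theorem 3.3, $\partial_{x_0}\mathcal X$ and its inverse are bounded by $2\varepsilon^{-C_1}$. Define $V^\natural$ and $\Theta$ by
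$$\partial_t\mathcal X=V^\natural(t,\mathcal X),\qquad\partial_{x_0}\mathcal X=\Theta(t,\mathcal X).$$
By (4.2) and (4.6), $V^\natural=V[U]+O(\varepsilon^R)$ in $C^m$. From now on $V,B,G$ refer to the solution $u$. By (4.9),
$$\|V^\natural\|_{C^m}\le1,\qquad\|V-V^\natural\|_{C^2}\le C\varepsilon^{R/2}.\tag{4.12}$$
For $\theta\in\mathbb R^2$, the variational equation reads
$$(\partial_t+V^\natural\cdot\nabla)\Theta\theta=(\Theta\theta\cdot\nabla)V^\natural.\tag{4.13}$$
Differentiating it in $x_0$ and using Duhamel's formula repeatedly gives
$$\|\Theta\|_{C^{m-1}}+\|\Theta^{-1}\|_{C^{m-1}}\le\varepsilon^{-C_*}.\tag{4.14}$$

*The differentiated equation.* For $m$ large, (W1) and the equation show that Lemma 5.4 with $\rho=1/2$ applies to the path $u$. Let $\partial=\theta\cdot\nabla$, and let $L_j$ be the $j$-fold commutator of $\partial$ with $X'(u)$. Translation invariance and the Faà di Bruno formula give
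$$\partial^kX(u)=\sum_{j=0}^4\binom kjL_j\partial^{k-j}u+F_k,\qquad\|F_k\|_2\le C(1+\|u\|_{k-1}).\tag{4.15}$$

Indeed, the sum contains exactly the terms in which one factor carries at least $k-4$ derivatives. By (W1), each other term is bounded by $C\prod\|u\|_{k_i+4}$, with $k_i\le k-5$ and $\sum k_i=k$. Interpolating between $H^9$ and $H^{k-1}$, the total power of $\|u\|_{k-1}$ is $\sum(k_i-5)_+/(k-10)\le1$.

Set $(h',\varphi')=\mathcal B^{-1}\partial^{k-1}u$ and
$$y=\mathcal B^{-1}\partial^ku-\big(0,\ k(\partial B)h'\big).$$
This is a homogeneous polynomial of degree $k$ in $\theta$. We measure its coefficients in the norms $|\cdot|_\sigma$ of (5.2), and put
$$\mathfrak l=1+\|u\|_{k-3/4}+|y|_{-1/2}.$$
We write $\equiv$ for equality up to terms whose $|\cdot|_0$ norm is at most $C\mathfrak l$. Direct differentiation gives
$$\nabla_\theta y=k\nabla(h',\varphi')-\big(0,\ k(k-1)(\partial B)\nabla\partial^{k-2}\eta\big)\equiv k\nabla(h',\varphi').\tag{4.16}$$
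In particular $\|h'\|_{H^{1/4}}+\|\varphi'\|_{H^{3/4}}\le C\mathfrak l$.

By (W2) and Lemma 5.4, each $L_j$ is bounded from $H^{5/4}$ to $H^{1/4}$. So $F_k$ and the terms with $j\ge2$ in (4.15) are negligible. For $j=1$, write $M_1$ for the first component of $M$. Then (W2) gives
$$\mathcal B^{-1}L_1\partial^{k-1}u=\big(0,(\partial B)M_1(h',\varphi')\big)+[\partial,M](h',\varphi')-M\big(0,(\partial B)h'\big).$$
The operators $M$ and $\mathcal L_u$ agree on vectors with zero first component. Therefore
$$y_t-\mathcal L_uy\equiv k[\partial,M](h',\varphi')+k\Big(0,\ (\partial B)\big(M_1(h',\varphi')-h'_t\big)-(\partial B_t)h'\Big).$$

By (4.15) at order $k-1$, $\|h'_t-M_1(h',\varphi')\|_{H^{1/4}}\le C\mathfrak l$, so the last vector is negligible. Also $\|[\partial,G]\varphi'\|_{H^{-1/4}}\le C\mathfrak l$, so that $[\partial,M](h',\varphi')\equiv-\partial V\cdot\nabla(h',\varphi')$. With (4.16), we arrive at
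$$y_t-\mathcal L_uy\equiv-\big((\theta\cdot\nabla)V\big)\cdot\nabla_\theta y.\tag{4.17}$$

*Removing the stretching term.* Put $\tilde y(t,x;\theta)=y(t,x;\Theta(t,x)\theta)$. On coefficients, this is multiplication by a matrix $\mathsf T$ which is polynomial in $\Theta$. Its inverse is polynomial in $\Theta^{-1}$.

By (4.13), the term $((\partial_t+V\cdot\nabla)\mathsf T)y$ cancels the contribution of the right side of (4.17), up to terms containing $V-V^\natural$ or its gradient. The only other new term is $[G,\mathsf T]y_2$, in the first component. Lemma 5.4 bounds it in $H^{-1/4}$ by $\varepsilon^{-C_*}|y|_{-1/2}$. Using (4.12) and (4.14), we get
$$|\tilde y_t-\mathcal L_u\tilde y|_0+|\tilde y|_{-1/2}\le\varepsilon^{-C_*}\big(\mathfrak l+\varepsilon^{R/2}|y|_0\big).$$
Let $Y=1+\sup_{[0,T]}|y|_0$. Since $T\le\varepsilon^{-r}$, Lemma 5.4 gives
$$Y\le\varepsilon^{-C_*}\big(\sup\mathfrak l+\varepsilon^{R/2}Y\big).\tag{4.18}$$

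The definition of $y$ gives $\|u\|_{k-1/4}\le C|y|_0$ and $|y|_{-1}\le C\|u\|_{k-3/4}$. By interpolation, $\|u\|_{k-3/4}\le CY^{1-1/(2k)}$, and then $\mathfrak l\le CY^{1-1/(4k)}$. If $R\ge2C_*+2$, the last term in (4.18) is absorbed, and we conclude that
$$\|u(t)\|_{k-1/4}\le\varepsilon^{-C_2}\qquad\text{on }[0,T],\tag{4.19}$$
where $C_2$ depends only on $r$ and $m$.

**Step 7. Close the argument.**

Since $k=4m+1$ and $\|U\|_k\le1$, (4.11) and (4.19) give
$$\|w\|_m\le C\|w\|_{-1/4}^{3/4}\|w\|_{k-1/4}^{1/4}\lesssim\varepsilon^{\frac34(R-C_1-2r)-\frac14C_2}.$$
None of $C_1,C_2,C_*$ depends on $R$. We may therefore require also $R\ge3C_1+6r+C_2+4$. Then $\|w\|_m\le\frac12\varepsilon^{R/2}$, which improves (4.9). By continuity and (W4), $u$ exists and satisfies (4.9) and (4.19) up to time $\varepsilon^{-r}$.

Let $N'\to\infty$. By (4.19), the equation and the Arzelà–Ascoli theorem, a subsequence converges in $C_tH^{k-1}$. The limit is the solution with the original datum, and it satisfies (4.9). Thus $z(t)=\zeta(t)+O(\varepsilon^2)$ in $H^{m-1}$. By (3.6), the left side of (1.4), with $m-1$ in place of $m$, is $O(\varepsilon^{4/3})$, hence at most $\varepsilon^{5/4}$. ∎

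## 5 Appendix: Properties of the tame class and of the linearized system

The first lemma shows that the class is stable under brackets and that its vector fields are tame. For a tangent vector $w=(\delta z,\delta x,\delta p)$, put $\delta I_\xi=2\operatorname{Re}(\bar z_\xi\delta z_\xi)$ and
$$\|w\|=\sum\beta_\xi^{-1}|\delta z_\xi|+\mu^{-2}\sum|\delta I_\xi|+|\delta x|+\mu^{-2}|\delta p|.\tag{5.1}$$
For $z\in\mathcal D_1$ we have $|w|\lesssim\|w\|\lesssim\mu^{-2}|w|$.

**Lemma 5.1.** *Let $F\in\mathcal T(S;\lambda,\mu)$ and $F'\in\mathcal T(S';\lambda,\mu)$.*

*(1) $FF'\in\mathcal T(SS';\lambda,\mu)$ and $\{F,F'\}\in\mathcal T(SS'\mu^{-2};\lambda,\mu)$.*

*(2) If $F$ is admissible, then for $z\in\mathcal D_1$ and $p=0$,*
$$|\partial_{\bar z_\xi}F|\lesssim S\mu^{-2}b_\xi,\qquad|\{I_\xi,F\}|\lesssim S.$$

*(3) Let $F$ be admissible, and let $\mathcal N'(I,p)$ be real with second derivatives $O(1)$. Along an orbit of $\mathcal N'+F$ with $z\in\mathcal D_1$ and $p=0$, solutions of the linearized equation satisfy*
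$$\Big|\frac d{dt}\|w\|\Big|\lesssim(S\mu^{-2}+\mu^2)\|w\|.$$

*Proof.* (1) We have $e_\nu e_{\nu'}=I^{\alpha'}e_{\nu+\nu'}$, where $2\alpha'_\xi=|\nu_\xi|+|\nu'_\xi|-|\nu_\xi+\nu'_\xi|$. Moreover $|\partial^\alpha I^{\alpha'}|\lesssim\mu^{-2|\alpha|}\prod\beta_\xi^{2\alpha'_\xi}$. This gives the product rule. By (2.2),
$$\{fe_\nu,f'e_{\nu'}\}=ff'\{e_\nu,e_{\nu'}\}-i\big(fD_\nu f'-f'D_{\nu'}f\big)e_\nu e_{\nu'}.$$
The bracket $\{e_\nu,e_{\nu'}\}$ is a bounded combination of the monomials $I_\xi^{-1}I^{\alpha'}e_{\nu+\nu'}$ with $\alpha'_\xi>0$. So every term costs $O(\mu^{-2})$ compared with the product.

(2) When $\partial_{\bar z_\xi}$ falls on $F_\nu$, it produces the factor $z_\xi$ and costs $\mu^{-2}$. Suppose it falls on $e_\nu$. Since $\kappa(\nu)=0$, one of the remaining factors has a wave vector with $|\xi'|\ge|\xi|/K$. By (2.1), the term is
$$O\big(Sb_{\xi'}/(\beta_\xi\beta_{\xi'})\big)=O(S\mu^{-2}b_\xi).$$
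The second bound follows from (2.2).

(3) By (2.4), $|dF'\cdot w|\lesssim S'\|w\|$ for every $F'$ of size $S'$. The contributions of $F$ to $\dot I_\xi$, $\dot p$, $\dot x$ and $e^{i\xi\cdot x}\dot z_\xi$ lie in the class, with sizes $S$, $S$, $S\mu^{-2}$ and $S\mu^{-2}\beta_\xi$. This gives the rate $S\mu^{-2}$.

The flow of $\mathcal N'$ fixes $I$ and $p$. It rotates $\delta z_\xi$, which does not change $|\delta z_\xi|$. Its other contributions to $\delta\dot z_\xi/\beta_\xi$ and $\delta\dot x$ are $O(|\delta I|+|\delta p|)=O(\mu^2\|w\|)$. ∎

Tame maps change the Gaussian measure very little.

**Lemma 5.2.** *Let $\Psi:\mathcal D_{1/2}\to\mathcal D_1$ be injective and volume preserving, and suppose it moves each $z_\xi$ by $O(\varepsilon^{1/3}b_\xi)$. Then $\mathbb G(\Psi^{-1}\mathcal S)\le2\mathbb G(\mathcal S)$ for every Borel set $\mathcal S$.*

*Proof.* The density of $\mathbb G$ is a constant times $\exp(-\sum|z_\xi|^2/a_\xi^2)$. Under $\Psi$ the exponent changes by $O(\varepsilon^{1/3})$. ∎

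The next lemma contains all the arithmetic. For $n\in\mathbb Z^2\setminus0$, regard
$$\omega_n=(Q_1n_1^2+2Q_2n_1n_2+Q_3n_2^2)^{1/4}$$
as an analytic function on the convex cone of positive definite $Q$.

**Lemma 5.3.** *Let $\mathbb T$ be Diophantine. For each $K$ there is $C$ with the following property. Let $f=q(\omega_{n^1},\dots,\omega_{n^K})$, where $q$ is an integer polynomial of degree at most $K$, and $\|q\|,|n^i|\le Y$ with $Y\geq2$. Then either $f$ vanishes for all $Q$, or $|f|\ge Y^{-C}$ at the torus $\mathbb T$.*

*Moreover, if $\omega(\nu)=0$ on $\mathbb T$, then $\omega(\nu')=0$ for the restriction $\nu'$ of $\nu$ to any line through the origin.*

*Proof.* The function $f$ is a root of the monic polynomial
$$\prod_{j\in(\mathbb Z/4)^K}\big(t-q(i^{j_1}\omega_{n^1},\dots,i^{j_K}\omega_{n^K})\big).$$
By symmetry, its coefficients are integer polynomials in the $\omega_{n^i}^4$. They are thus integer polynomials in $Q$, of bounded degree and with coefficients at most $Y^C$.

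Suppose $f\not\equiv0$. By analyticity, $f$ is still a root after we cancel the largest possible power of $t$. So
$$q_0(Q)=-f\,\big(q_1(Q)+q_2(Q)f+\cdots\big)$$
with $q_0\neq0$. The lower bound follows from (1.2).

If $\omega(\nu)=0$ on $\mathbb T$, it therefore vanishes for all $Q$. Passing to forms of rank one, we get $\sum\nu_n|n\cdot\mathbf w|^{1/2}=0$ for all $\mathbf w\in\mathbb R^2$. The terms on the line of a primitive vector $n$ add up to a multiple of $|n\cdot\mathbf w|^{1/2}$. Near a nonzero $\mathbf w\perp n$ all other terms are smooth, so this multiple is zero. ∎

The last lemma expresses the conservation of wave action at high frequency. Its proof is a symplectic block diagonalization of the kind used in [BBHM]. Put
$$|y|_\sigma=\|y_1\|_{H^{\sigma-1/4}}+\|y_2\|_{H^{\sigma+1/4}}.\tag{5.2}$$

**Lemma 5.4.** *For each $\rho>0$ there are $\ell$ and $C$, independent of $T$, with the following property. Let $u$ be a smooth path on $[0,T]$ with $\|\partial_t^iu\|_\ell\le1/\ell$ for $i\le\ell$. Then every smooth $y$ satisfies*
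$$\sup_{[0,T]}|y|_0\le C\Big(|y(0)|_0+\int_0^T\big(|y|_{-\rho}+|y_t-\mathcal L_uy|_0\big)\,dt\Big).\tag{5.3}$$
*Moreover, $G(\eta)$ and its commutators with up to four coordinate derivatives have norm at most $C$ from $H^{\sigma+1}$ to $H^\sigma$, for $\sigma=\pm1/4$. For any function $\phi$, the commutator $[G(\eta),\phi]$ has norm at most $C\|\phi\|_{C^\ell}$ on $H^{-1/4}$.*

*Proof.* If the lemma were false, there would be a counterexample with $C=\ell$ for every large $\ell$. These paths form a family that is bounded in $C^\infty$ and small in any fixed norm. So it suffices to prove uniform estimates for such a family. The statements about $G(\eta)$ then follow from (W3).

Below, $OPS^\sigma$ denotes families of real operators which are bounded in that class together with each time derivative. Let $\mathbb J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Call $L$ Hamiltonian if $\mathbb JL$ is symmetric. The operator $\mathcal L_u$ is Hamiltonian, and time dependent symplectic changes of unknown preserve this property.

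Choose $P\in OPS^{-1/4}$ with principal symbol $(\mathfrak a/\mathfrak g)^{1/4}$, of the form $\langle D\rangle^{-1/4}$ times a small perturbation of the identity. It is invertible. The map $\operatorname{diag}(P,(P^*)^{-1})$ is symplectic, and it turns $|\cdot|_\sigma$ into a norm equivalent to that of $H^\sigma$. By (W3), it changes $\mathcal L_u$ into a Hamiltonian operator
$$L=-V\cdot\nabla+\mathrm{Op}(\sqrt{\mathfrak a\mathfrak g})\,\mathbb J\quad\text{modulo }OPS^0.\tag{5.4}$$
Its symmetric part $\Sigma=\frac12(L+L^*)=\frac12(L+\mathbb JL\mathbb J)$ belongs to $OPS^0$ and anticommutes with $\mathbb J$.

Suppose $\Sigma\in OPS^{-\sigma}$ with $\sigma\ge0$. Take a symmetric scalar operator $P_1\in OPS^{-1/2}$ with principal symbol $(\mathfrak a\mathfrak g)^{-1/2}$, and put
$$F=\tfrac14(\Sigma\mathbb JP_1+P_1\Sigma\mathbb J)\in OPS^{-\sigma-1/2}.$$
This operator is symmetric and anticommutes with $\mathbb J$, so $e^F\in OPS^0$ is symplectic. Modulo $OPS^{-\sigma-1/2}$,
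$$e^FLe^{-F}+(\partial_te^F)e^{-F}=L+\big[F,\mathrm{Op}(\sqrt{\mathfrak a\mathfrak g})\mathbb J\big]=L-\Sigma .$$
The new operator is Hamiltonian, has the form (5.4), and has symmetric part in $OPS^{-\sigma-1/2}$. After finitely many steps, $\Sigma\in OPS^{-\rho}$. The $L^2$ energy identity for the final unknown gives (5.3). ∎
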